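\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{remark}[theo]{Remark}

\newcommand{\mc}{\mathcal}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\nn}{\mathbb{N}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\hh}{\mathbb{H}}
\newcommand{\dd}{\mathbb{D}}
\newcommand{\eps}{\epsilon}
\newcommand{\pl}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cS}{\mathcal{S}}

\title[Resolvent on asymptotically hyperbolic manifolds with cusps]{Resolvent of the Laplacian on asymptotically hyperbolic manifolds with cusps of any rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

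\begin{abstract}
We continue meromorphically the resolvent of the Laplacian for even asymptotically hyperbolic metrics whose cusps, of arbitrary rank and holonomy, are only asymptotic to the constant curvature models. The continuation holds on the optimal exponentially weighted spaces, and it reaches the whole complex plane if the holonomy is Diophantine. For a Liouville cusp of rank $k$ in which the metric starts to oscillate at order $\tau$, it reaches the line $\re s=k/2-\tau$, and this line can be a natural boundary.
\end{abstract}
\maketitle

\section{Introduction}

The resolvent $R_g(s)=(\Delta_g-s(n-s))^{-1}$ of an $(n+1)$-dimensional manifold which is hyperbolic at infinity has been continued across the continuous spectrum in two settings. In the first, the curvature varies but there are no cusps. This is the theorem of Mazzeo and Melrose \cite{MM} on asymptotically hyperbolic metrics. Guillarmou \cite{G1} showed that the continuation is meromorphic in all of $\cc$, with poles of finite rank, if the metric is even, and that essential singularities occur generically otherwise. Vasy \cite{Vas} gave a different proof in the even case; see also \cite{Zw}.

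The second setting is that of geometrically finite quotients $\Gamma\backslash\hh^{n+1}$, where the difficulty lies in the cusps of nonmaximal rank. Froese, Hislop and Perry \cite{FHP} treated dimension three, and Guillarmou \cite{G2} treated rational cusps, working on exponentially weighted spaces. Bunke and Olbrich \cite{BO} continued the Eisenstein series and the scattering operator. Guillarmou and Mazzeo \cite[Theorems 1.1 and 6.1]{GM} then proved, for every geometrically finite quotient, that $\psi R_g(s)\psi$ continues to $\cc$ when the cutoff $\psi$ vanishes near the cusps. Borthwick and Guillarmou \cite{BG} made this quantitative, and bounded the number of poles polynomially under a Diophantine condition on the holonomy.

These proofs start from explicit formulas on the model cusp. The metric can be changed away from the cusps \cite[Remark 6.2]{GM}, but in the cusps its curvature must be exactly $-1$. Cusps of variable curvature appear in the theory of fibred cusp metrics \cite{Vai,Mu}. There, however, the cusp does not meet a conformal boundary, and its cross-section is fibred, whereas that of an irrational cusp is foliated with non-closed leaves.

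We prove here a theorem containing both settings, in which the curvature may vary everywhere. It turns out that the result of \cite{GM} is stable under such perturbations exactly when the holonomy is Diophantine.

A cusp of rank $k$ is modelled on the quotient of $\{x>0\}\subset\rr_x\times\rr_y^{n-k}\times\rr^k_z$ by a group $\Gamma_\infty$ which rotates $y$ and acts cocompactly on $z$. Put $r=|(x,y)|$. We consider metrics $g=\bar g/x^2$ which are even and asymptotically hyperbolic at $x=0$, and which in each cusp satisfy
\[
\bar g=dx^2+dy^2+dz^2+\mc O(1/r),
\]
with coefficients smooth in $1/r$, $(x,y)/r$ and $z$. We call $(X,g)$ an \emph{even asymptotically hyperbolic manifold with cusps}; see Definition \ref{def}. The \emph{oscillation order} of a cusp is the largest $\tau\in\nn\cup\{\infty\}$ such that $\pl_z\bar g=\mc O(r^{-\tau})$. It is always at least $1$.

For $b\geq0$, let $m(b)\in\nn_0\cup\{\infty\}$ be the least degree in $y$ of a nonzero $\Gamma_\infty$-invariant function $Y(y,z)$, polynomial in $y$, with $\Delta_zY=b^2Y$. Following \cite{BG}, we call the cusp \emph{Diophantine} if there are $c,\gamma>0$ such that
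\begin{equation}\label{dioph}
b\geq c\,(1+m(b))^{-\gamma}\qquad\text{for all }b>0 .
\end{equation}
Otherwise we call it \emph{Liouville}. With $k_j$ and $\tau_j$ the rank and the oscillation order of the $j$-th cusp, set
\[
s_X:=\max\{k_j/2-\tau_j:\ \text{the $j$-th cusp is Liouville}\},\qquad\max\emptyset=-\infty .
\]

\begin{theo}\label{th1}
Let $(X,g)$ be an even asymptotically hyperbolic manifold with cusps, and let $o\in X$. For every $N>0$ the family
\[
e^{-N\operatorname{dist}(o,\cdot)}\,R_g(s)\,e^{-N\operatorname{dist}(o,\cdot)}:L^2(X)\to L^2(X)
\]
continues meromorphically from $\{\re s>n/2\}$ to $\{\re s>\max(n/2-N,s_X)\}$, with poles of finite rank. In particular, $R_g(s):C_0^\infty(X)\to C^\infty(X)$ is meromorphic in $\cc$ if each cusp is Diophantine or has infinite oscillation order.
\end{theo}

For a geometrically finite hyperbolic metric all the $\tau_j$ are infinite. We thus recover the theorem of Guillarmou and Mazzeo, with no cutoff and no arithmetic condition. The bound $n/2-N$ cannot be lowered if the conformal boundary is nonempty (Remark \ref{sharpN}), and evenness cannot be dropped, by \cite{G1}. The bound $s_X$ is optimal too, for every Liouville cusp and every order.

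\begin{theo}\label{th2}
Let $(X,g_0)$ be a geometrically finite hyperbolic manifold with a Liouville cusp of rank $k$, and let $\tau\in\nn$. There is a real function $\phi=\mc O(r^{-\tau})$, supported in this cusp, such that the metrics $g_t=e^{2t\phi}g_0$, $t\in\rr$, are even asymptotically hyperbolic with cusps and have the following property. For $t$ outside a meagre set, the resolvent $R_{g_t}(s):C_0^\infty(X)\to\mc D'(X)$, which is meromorphic in $\{\re s>k/2-\tau\}$, has no meromorphic continuation across any point of the line $\re s=k/2-\tau$.
\end{theo}

\subsection{An outline of the proof}
We construct no Schwartz kernels. As in Vasy's method \cite{Vas}, we conjugate by $x^s$ and set up a Fredholm problem on Sobolev spaces whose order depends on $\re s$. We do so on the double of $X$, which was attached to even metrics in \cite{G1}. There the operator is elliptic apart from a term $\nu x^{-1}\pl_x$, and this term is handled by a first order equation for the Fourier transform.

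In a cusp we split functions into a part independent of $z$ and an oscillating part, as is usual for fibred cusps \cite{Vai}. The first part is treated by the Mellin transform \cite{LM,Me}. On the second, $\Delta_z$ has no spectral gap if the holonomy is irrational. We use the observation of \cite{GM} that small frequencies $b$ come with spherical harmonics of high degree, and turn it into an a priori estimate which survives perturbation.

The problem then becomes Fredholm of index zero once finitely many outgoing solutions are added to its domain. Small divisors enter only in the construction of these solutions. If \eqref{dioph} holds, they can be built to all orders. If not, they can still be built up to order $2\tau$, since an oscillating coefficient must act twice to return to the $z$-independent part.

For Theorem \ref{th2} we show that a frequency $b$ contributes about $b^{2s-k+2\tau}$ to the second variation of the resolvent in $t$. The extension theorem of E.~E.~Levi transfers the resulting natural boundary to the resolvent itself.

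\subsection{Consequences}
Together, the two theorems give the following.

\begin{cor}
Let $X$ be a geometrically finite hyperbolic manifold. The resolvent is meromorphic in $\cc$ for every even asymptotically hyperbolic metric on $X$ with the same model cusps if and only if all the cusps are Diophantine.
\end{cor}

Rational cusps are Diophantine, since their frequencies $b$ form a discrete set. There is therefore no restriction on cusps of maximal rank, nor in dimension at most three. In dimension four, the screw motion $(y,z)\mapsto(e^{2\pi i\alpha}y,z+1)$ of $\cc\times\rr$ has the frequencies $2\pi|p-m\alpha|$, $p,m\in\mathbb Z$. Its cusp is Liouville exactly when $\alpha$ is a Liouville number.

If $\tau\geq3$, the curvature of the metrics of Theorem \ref{th2} tends to $-1$ at infinity, and it is uniformly close to $-1$ for small $t$. On the other hand, if all covariant derivatives of $g$ with respect to the model metric are bounded in the cusps, then $\tau_j=\infty$ (see \S2), and the resolvent continues to $\cc$ whatever the holonomy.

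\subsection{Organization of the paper}
The metrics are defined in \S2, and the estimate near the conformal boundary is proved in \S3. We study the exact cusp in \S4 and construct outgoing solutions in a perturbed cusp in \S5. Theorem \ref{th1} is proved in \S6 and Theorem \ref{th2} in \S7.

\section{Geometry of asymptotically hyperbolic manifolds with cusps}

All Laplacians are nonnegative. Let $1\leq k\leq n$ and $d=n-k$. A \emph{cusp group} of rank $k$ is a group $\Gamma_\infty$ of maps
\[
(x,y,z)\mapsto(x,A_\gamma y,O_\gamma z+v_\gamma),\qquad A_\gamma\in\mathrm O(d),\ O_\gamma\in\mathrm O(k),\ v_\gamma\in\rr^k,
\]
whose action on $\rr^k$ is free, properly discontinuous and cocompact. We write $w=(x,y)=r\omega$ with $\omega\in S^d$, and
\[
\omega_0=x/r,\qquad Z=\Gamma_\infty\backslash\rr^{n+1},\qquad\Sigma=\Gamma_\infty\backslash(S^d\times\rr^k).
\]
Let $\cS^l$ be the space of functions $r^{-l}c(1/r,\omega,z)$ on $\{r\geq1\}$, where $c$ is smooth on $[0,1]\times S^d\times\rr^k$ and bounded with all its derivatives.

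\begin{defi}\label{def}
A connected manifold $(X,g)$ is \emph{even asymptotically hyperbolic with cusps} if there are a Riemannian manifold $(M,\bar g)$, an isometric involution $\iota$ of $M$ and a smooth function $x$ with $\iota^*x=-x$, such that:
\begin{enumerate}
\item $X=\{x>0\}$ and $g=\bar g/x^2$. The possibly empty set $\{x=0\}$ is fixed pointwise by $\iota$, and $|dx|_{\bar g}=1$ on it.
\item $M$ is the union of a compact set and finitely many disjoint closed ends. Each end is identified with the subset $\{r\geq1\}$ of some $Z$ as above, in such a way that $x$ is the first coordinate and $\iota$ is the reflection in $x$.
\item In each end the coefficients of $\bar g-(dw^2+dz^2)$ belong to $\cS^1$.
\end{enumerate}
\end{defi}

A geometrically finite manifold $\Gamma\backslash\hh^{n+1}$ is of this kind. Indeed, $\Gamma$ acts conformally on $S^{n+1}$ and commutes with the reflection in $S^n$. Take $M=\Gamma\backslash(S^{n+1}\setminus\Lambda_\Gamma)$, where $\Lambda_\Gamma$ is the limit set. After a dilation in each cusp, (2) is the decomposition into a compact set and standard cusp regions \cite{Bow}, \cite[\S2]{GM}. For $\bar g$ take any $\iota$-invariant metric in the conformal class which equals $dw^2+dz^2$ in the ends.

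In the frame $x\pl_w,x\pl_z$ the hyperbolic connection has constant coefficients, and $g$ has the components $\bar g_{ij}$. If all hyperbolic covariant derivatives of $g$ are bounded, then $x^{|\alpha|}\pl_z^\alpha\bar g_{ij}$ is bounded for all $\alpha$. Each Taylor coefficient of $\bar g_{ij}$ at $1/r=0$ is then a bounded polynomial in $z$, so that $\tau=\infty$.

We extend $r$ to a smooth positive even function on $M$, with $r<1$ off the ends, and put
\[
\omega_0=x/r,\qquad\rho=x/r^2 .
\]
The function $\rho$ is bounded, and $\{\rho\geq\eps\}$ is a compact subset of $X$ for $\eps>0$.

\begin{lem}\label{geom}
The metric $g$ is complete, $\rho$ is comparable to $e^{-\operatorname{dist}(o,\cdot)}$, and the essential spectrum of $\Delta_g$ is contained in $[n^2/4,\infty)$.
\end{lem}
\begin{proof}
The function $|d\log\rho|^2_g-1=|dx-2\omega_0dr|^2_{\bar g}-1$ vanishes at $x=0$. In the ends it vanishes identically for the flat metric, so it lies in $\cS^1$. It is therefore $\mc O(\rho)$. Integration along arbitrary curves, and along the gradient lines of $\rho$, gives $\operatorname{dist}(o,\cdot)=-\log\rho+\mc O(1)$ and completeness.

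Given $\eps>0$, cover $\{x=0\}$ and the far part of the ends by finitely many open sets on which $g$ is $(1+\eps)$-bi-Lipschitz to a piece of $\hh^{n+1}$ or of a model cusp. On these models $\|dU\|^2\geq\frac{n^2}4\|U\|^2$, by Hardy's inequality in $x$. A subordinate quadratic partition of unity, smooth on $M$ and locally constant for large $r$, has $g$-gradients $\mc O(\rho)$. Hence $\|dU\|^2\geq(\frac{n^2}4-C\eps)\|U\|^2$ when $U$ is supported where $\rho$ is small enough.
\end{proof}

The operators $\Delta_z$ and $\Delta_{S^d}$ commute, and their sum is the Laplacian of the compact manifold $\Sigma$. Thus $\Delta_z$ has pure point spectrum. We denote by $\Pi_b$ the projector onto $\ker(\Delta_z-b^2)$, acting for each fixed $r$. Then $\Pi:=\Pi_0$ is the mean value in $z$, and we put $\Pi^\perp=1-\Pi$. Expanding a harmonic polynomial of $w$ in powers of $x$ shows that the range of $\Pi_b$ contains no spherical harmonics of degree less than $m(b)$. Since the spectrum of $\Sigma$ is discrete,
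\begin{equation}\label{finite}
\{b:\ b+m(b)\leq T\}\quad\text{is finite for every }T .
\end{equation}

Throughout the paper we use the parameters
\[
\nu=2s-n+1,\qquad\sigma=k-2s .
\]
Let $J$ be a smooth positive even function on $M$ which equals $\sqrt{\det\bar g}$ in the ends. From $\Delta_g=x^2\Delta_{\bar g}+(n-1)x\nabla x$, where $\nabla x$ is the $\bar g$-gradient, we obtain
\begin{equation}\label{defP}
\begin{split}
P(s):={}&Jr^2x^{-s-2}\big(\Delta_g-s(n-s)\big)x^s\\
={}&Jr^2\Big(\Delta_{\bar g}-\frac\nu x\nabla x+s\frac{\Delta_{\bar g}x}x+s(n-s)\frac{|dx|^2_{\bar g}-1}{x^2}\Big).
\end{split}
\end{equation}
By parity, the last two terms are smooth on $M$. We let $P=P(s)$ act on even functions on $M$.

\section{The Laplacian away from the cusps}

Fix a real number $\mu$ with
\begin{equation}\label{mu}
\mu\geq1,\qquad\mu+\re\nu>\tfrac12 .
\end{equation}

\begin{lem}\label{ode}
For $1\leq c\leq\kappa$ put $p(\xi)=(\xi^2+c^2)^{1/2}$ and $q(\xi)=(\xi^2+\kappa^2)^{1/2}$. Let $E_i$ be the space of even functions on $\rr$ with the norm $\|q^ip^\mu\hat u\|_{L^2}$. For even $u$,
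\begin{equation}\label{hardy}
\|p^{\mu-1}\widehat{x^{-1}\pl_xu}\|_{L^2}\leq C\|p^{\mu+1}\hat u\|_{L^2}.
\end{equation}
The operator $-\pl_x^2-\nu x^{-1}\pl_x+\kappa^2:E_1\to E_{-1}$ is an isomorphism. It and its inverse are holomorphic in $\nu$, and are bounded uniformly in $c,\kappa$ and locally uniformly in $\nu$.
\end{lem}
\begin{proof}
We work on $\xi>0$. By Hardy's inequality, the kernel $t^{-1}(\xi/t)^\alpha1_{t>\xi}$ is bounded on $L^2(\rr^+)$ if $\alpha>-\frac12$. The Fourier transform of $x^{-1}\pl_xu$ is $-V$, where $V(\xi)=\int_\xi^\infty t\hat u(t)\,dt$. This gives \eqref{hardy}. Since $p\leq q$, it also shows that the operator is bounded.

The equation to be solved is $q^2\hat u+\nu V=\hat f$, or equivalently $(q^{-\nu}V)'=-\xi q^{-\nu-2}\hat f$. If $u\in E_1$ then $V=\mc O(\xi^{1/2-\mu})$, so $q^{-\nu}V\to0$ at infinity by \eqref{mu}. Hence necessarily
\[
\hat u(\xi)=q(\xi)^{-2}\hat f(\xi)-\nu q(\xi)^{\nu-2}\int_\xi^\infty t\,q(t)^{-\nu-2}\hat f(t)\,dt .
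\]
Conversely, this formula gives a solution when $\hat f$ has compact support. For $t>\xi$ we have $\xi/t\leq p(\xi)/p(t)\leq q(\xi)/q(t)\leq1$. After inserting the weights, the kernel of the integral term is thus bounded by $|\nu|$ times
\[
\Big(\frac{p(\xi)}{p(t)}\Big)^\mu\Big(\frac{q(\xi)}{q(t)}\Big)^{\re\nu-1}\frac t{q(t)^2}\leq\frac1t\max\Big(1,\Big(\frac\xi t\Big)^{\mu+\re\nu-1}\Big).
\]
Hardy's inequality and density complete the proof.
\end{proof}

\begin{cor}\label{local}
Let $(M,\bar g,\iota,x)$ satisfy (1) of Definition \ref{def}. Let $A'$ be an $\iota$-invariant elliptic operator of second order with smooth complex coefficients, having the same principal symbol as $\Delta_{\bar g}$ near $x=0$. For even $u\in H^{\mu+1}$ supported in a fixed compact set,
\[
\|u\|_{H^{\mu+1}}\leq C\|(A'-\nu x^{-1}\nabla x)u\|_{H^{\mu-1}}+C\|u\|_{H^\mu}.
\]
\end{cor}
\begin{proof}
Commutators with even cutoffs are smooth first order operators, so the statement is local. It is standard away from $x=0$. Near a point of $\{x=0\}$, complete $x$ by even functions to coordinates which are orthonormal at that point. By parity, $x^{-1}(\nabla x-\pl_x)$ is a smooth vector field. So the operator differs from $\Delta_{\rr^{n+1}}-\nu x^{-1}\pl_x+1$ by a smooth operator whose principal coefficients vanish at the point. The model is an isomorphism $H^{\mu+1}\to H^{\mu-1}$ on even functions, by a Fourier transform in the other variables and Lemma \ref{ode} with $c=\kappa$. On a small neighbourhood the difference is absorbed, using $\|\psi v\|_{H^{\mu-1}}\leq\sup|\psi|\,\|v\|_{H^{\mu-1}}+C_\psi\|v\|_{H^{\mu-2}}$.
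\end{proof}

\section{The Laplacian on an exact cusp}

For the hyperbolic metric, \eqref{defP} becomes
\[
P_0=r^2(L+\Delta_z),\qquad L=\Delta_w-\nu x^{-1}\pl_x .
\]
We study this operator on $Z\setminus\{r=0\}$. From now on $s$ ranges over a bounded convex open set $\Omega$, and \eqref{mu} is assumed on $\overline\Omega$.

\subsection{Function spaces}
Choose $\chi\in C_0^\infty((\frac12,2))$ such that the functions $\chi_j=\chi(2^{-j}r)$, $j\in\mathbb Z$, sum to $1$. For $i\in\{-1,0,1\}$ put
\[
\|v\|_{i,j}=\big\|(1+\Delta_w+4^j\Delta_z)^{i/2}(1+\Delta_w+\min(1,4^j)\Delta_z)^{\mu/2}v\big\|_{L^2(Z)} .
\]
Multiplication by a fixed test function of $w$ is bounded in these norms uniformly in $j$, by Peetre's inequality. Let $\cH^i_\beta$ be the space of even distributions on $Z\setminus\{r=0\}$ with
\[
\|u\|^2_{\cH^i_\beta}=\sum_{j\in\mathbb Z}4^{-j\beta}\,\|\chi(|w|)u(2^jw,z)\|_{i,j}^2<\infty .
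\]
Then $\cH^i_\beta=r^\beta\cH^i_0$, and we take this as the definition for complex $\beta$. When $\beta$ depends on $s$, holomorphy of a family in $\cH^i_\beta$ is understood after division by $r^\beta$. The same norms make sense for the Cartesian components of $\Gamma_\infty$-invariant tensors, of either parity.

Let $H_b^\mu$ be the Sobolev space of the product cylinder $\rr_{\log r}\times\Sigma$, and write $dv_b$ for the volume form of this cylinder. The following properties are read off from the definition.
\begin{itemize}
\item[(a)] The components of $D=(r\pl_w,r\pl_z)$ map $\cH^i_\beta$ to $\cH_\beta^{i-1}$ for $i=0,1$.
\item[(b)] On $z$-independent functions, $\cH^i_\beta=r^\beta H_b^{\mu+i}$.
\item[(c)] On functions supported in $\{r\geq1\}$, we have $\cH^0_\beta=r^\beta H_b^\mu$ and
\[
r^{\beta-1}H_b^{\mu+1}\subset\cH^1_\beta\subset r^\beta H_b^{\mu+1},\qquad r^\beta H_b^{\mu-1}\subset\cH_\beta^{-1}.
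\]
\end{itemize}
By Lemma \ref{ode}, $P_0:\cH^1_\beta\to\cH_\beta^{-1}$ is bounded.

\subsection{The oscillating part}
The next result needs no arithmetic assumption.

\begin{prop}\label{osc}
Let $B>0$. There are $r_0,T$ and a bounded holomorphic family $G(s):\Pi^\perp\cH_\beta^{-1}\to\Pi^\perp\cH^1_\beta$, the same for all $|\beta|\leq B$ and commuting with every $\Pi_b$, such that:
\begin{enumerate}
\item $P_0Gf=f$ in $\{r>r_0\}$.
\item If $u\in\Pi^\perp\cH^1_B$ is supported in $\{r>r_0\}$ and $P_0u\in\cH^{-1}_\beta$, then $u\in\cH^1_\beta$ and $\|u\|_{\cH^1_\beta}\leq C\|P_0u\|_{\cH_\beta^{-1}}$.
\item On the range of $\Pi_b$ with $m(b)\geq T$, $G$ is a two-sided inverse of $P_0$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\Theta_j$ be the sum of the $\Pi_b$ with $b>0$ and $m(b)+2^jb\geq T$. We claim that
\begin{equation}\label{gain}
\|v\|_{0,j}\leq\eps(T)\|v\|_{1,j}\quad\text{if }v=\Theta_jv\text{ is supported in }\{\tfrac18\leq r\leq8\},
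\end{equation}
where $\eps(T)\to0$ as $T\to\infty$, uniformly in $j$. By orthogonality we may assume $v=\Pi_bv$. Fix a large $T'$. If $2^jb\geq T'$, then $\|v\|_{0,j}\leq\|v\|_{1,j}/T'$. If $2^jb<T'$, the two norms are equivalent to those of $L_z^2H_w^\mu$ and $L^2_zH_w^{\mu+1}$, with constants depending on $T'$. In this case $m(b)\geq T-T'$, so $\|v\|_{L^2}\leq8(T-T')^{-1}\|\pl_wv\|_{L^2}$, and interpolation gives \eqref{gain}.

Put $Q_j=(L+\Delta_z+4^{-j})^{-1}$. The dilation $w\mapsto2^jw$ turns it into $4^j(L+4^j\Delta_z+1)^{-1}$. Let $\xi'$ be dual to $y$, and apply Lemma \ref{ode} on the range of $\Pi_b$ with
\[
\kappa^2=1+|\xi'|^2+4^jb^2,\qquad c^2=1+|\xi'|^2+\min(1,4^j)b^2 .
\]
It shows that $(L+4^j\Delta_z+1)^{-1}$ exists and is uniformly bounded from $\|\cdot\|_{-1,j}$ to $\|\cdot\|_{1,j}$. Take $\tilde\chi\in C_0^\infty((\frac14,4))$ equal to $1$ on $\operatorname{supp}\chi$, and set
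\[
Q=\sum_j\tilde\chi_jQ_j\chi_jr^{-2}\Theta_j,\qquad\Theta=\sum_j\chi_j\Theta_j .
\]
Then $Q:\cH_\beta^{-1}\to\cH_\beta^1$ is bounded, $P_0Q=\Theta+K$ and $QP_0=\Theta+K'$, where
\begin{align*}
K&=\sum_jr^2\big([L,\tilde\chi_j]-4^{-j}\tilde\chi_j\big)Q_j\chi_jr^{-2}\Theta_j,\\
K'&=-\sum_j\tilde\chi_jQ_j\big([L,\chi_j]+4^{-j}\chi_j\big)\Theta_j .
\end{align*}
After dilation, the expressions in parentheses are $4^{-j}$ times fixed smooth first order operators in $w$. Such operators are bounded from $\|\cdot\|_{0,j}$ to $\|\cdot\|_{-1,j}$. By \eqref{gain}, the norms of $K$ on $\cH_\beta^{-1}$ and of $K'$ on $\cH^1_\beta$ are therefore at most $C_B\eps(T)$. We fix $T$ so that this is at most $\frac12$.

On the range of $\Pi^\perp$ put $G=Q(1+K)^{-1}$. Then
\[
P_0G=1-(1-\Theta)(1+K)^{-1},\qquad u=(1+K')^{-1}QP_0u\ \text{ if }\ \Theta u=u .
\]
The inverses are Neumann series, so they do not depend on $\beta$. By \eqref{finite}, $\Theta_j=\Pi^\perp$ for all large $j$, which gives (1) and (2). Finally $\Theta\Pi_b=\Pi_b$ if $m(b)\geq T$, which gives (3).
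\end{proof}

\subsection{The part independent of $z$}
On the range of $\Pi$ we have
\[
P_0=-(r\pl_r)^2+\sigma r\pl_r+A,\qquad A=\Delta_{S^d}-\nu\omega_0^{-1}\nabla\omega_0 ,
\]
where $A$ acts on even $\Gamma_\infty$-invariant functions on $S^d$. Thus $P_0(r^\zeta\psi)=r^\zeta I(\zeta)\psi$, with $I(\zeta)=A-\zeta(\zeta-\sigma)$.

\begin{lem}\label{ind}
For $s\in\Omega$, $\zeta$ in a bounded set and $j_0$ large enough, the operator
\[
\prod_{j=0}^{j_0}(\zeta-j)(\zeta-\sigma+j)\cdot I(\zeta)^{-1}:H^{\mu-1}(S^d)\to H^{\mu+1}(S^d)
\]
is holomorphic in $(s,\zeta)$. If $\sigma\notin\nn_0$, the kernel of $I(\sigma)=A$ consists of the constants.
\end{lem}
\begin{proof}
By Corollary \ref{local} on $S^d$, the operator $I(\zeta)$ is semi-Fredholm. Its index is zero, as one sees by deforming $\nu$ to $0$. If $p$ is a homogeneous polynomial of degree $j$, even in $x$, then
\[
Ap=j(j-\sigma)p+Lp\quad\text{on }S^d ,
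\]
and $Lp$ is a polynomial of degree $j-2$. Hence $I(\zeta)$ is triangular for the filtration by degree, with diagonal entries $-(\zeta-j)(\zeta-\sigma+j)$. On the quotient by the polynomials of degree at most $j_0$ it has dense range and index zero, so it is invertible, with holomorphic inverse. On those polynomials, $\prod_{j\leq j_0}(A-j(j-\sigma))=0$. This proves the first assertion. The second follows from the same argument with $\zeta=\sigma$ and $j_0=0$.
\end{proof}

Since $\mu$ may be increased, the lemma also holds on smooth functions. For $\sigma\notin\nn_0$ the poles of $I(\zeta)^{-1}$ are simple. We put
\[
\pi_j(s)=\operatorname{Res}_{\zeta=\sigma-j}I(\zeta)^{-1},\qquad j\in\nn_0 .
\]
This operator is meromorphic in $s$, with poles only where $\sigma\in\nn_0$. Its range is a finite dimensional space of smooth functions $p$ satisfying $P_0(r^{\sigma-j}p)=0$.

\begin{prop}\label{mellin}
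If $\beta\in\rr$ is not in $\nn_0\cup(\re\sigma-\nn_0)$, then $P_0:\Pi\cH^1_\beta\to\Pi\cH_\beta^{-1}$ is an isomorphism. Suppose that $\sigma<0$ and that $\beta'<\beta<0$ are two such weights. If $u\in\Pi\cH^1_\beta$ and $P_0u\in\cH_{\beta'}^{-1}$, then
\[
u-\sum_{\beta'<\sigma-j<\beta}r^{\sigma-j}p_j\in\cH^1_{\beta'}\qquad\text{for some }p_j\in\operatorname{ran}\pi_j(s).
\]
\end{prop}
\begin{proof}
Let $\la=\operatorname{Im}\zeta$, and apply Corollary \ref{local} on $\rr^{1+d}$ to $\chi(r)r^{i\la}\psi(\omega)$. For $\re\zeta$ bounded and $|\la|$ large the lower order terms are absorbed, and we get
\[
\|(\la^2+\Delta_{S^d})^{\frac{\mu+1}2}\psi\|_{L^2}\leq C\|(\la^2+\Delta_{S^d})^{\frac{\mu-1}2}I(\zeta)\psi\|_{L^2}.
\]
Together with Lemma \ref{ind} and (b), this allows us to invert $P_0$ by the Mellin transform along $\re\zeta=\beta$. Moving the contour to $\re\zeta=\beta'$ gives the second assertion.
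\end{proof}

\section{Outgoing solutions in a perturbed cusp}

We now work in one end of $M$. Let $\mc W^l$ be the space of operators which commute with $\iota$ and $\Gamma_\infty$ and are finite sums of terms
\[
D^\alpha c\,D^{\alpha'}\quad(|\alpha|,|\alpha'|\leq1)\qquad\text{and}\qquad c\,r^2x^{-1}\pl_x ,
\]
with coefficients $c\in\cS^l$ polynomial in $s$. By (a), (c) and \eqref{hardy}, on functions supported in the end,
\begin{equation}\label{Wmap}
\mc W^l:\cH^1_\beta\to\cH^{-1}_{\beta-l}.
\end{equation}
The divergence form matters here, because $r\pl_zc$ need not decay when $c\in\cS^1$.

\begin{lem}\label{struct}
We have $P=P_0+W_\circ+W$, where $W_\circ\in\mc W^1$ has $z$-independent coefficients, $W\in\mc W^l$ for every integer $l\leq\tau$, and $\Pi W\Pi=0$.
\end{lem}
\begin{proof}
Put $h^{ij}=J\bar g^{ij}\in\delta^{ij}+\cS^1$, where the index $0$ refers to $x$. By \eqref{defP},
\[
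r^{-2}P=-\pl_ih^{ij}\pl_j-\frac\nu xh^{0j}\pl_j-s\sum_{i\neq0}\Big[\pl_i,\frac{h^{i0}}x\Big]-s\frac{\pl_xh^{00}}x+s(n-s)\frac{h^{00}-J}{x^2}.
\]
The functions $h^{i0}$ with $i\neq0$ and $\pl_xh^{00}$ are odd. The function $h^{00}-J$ is even and vanishes at $x=0$. Therefore
\[
h^{i0}/\omega_0,\qquad r\pl_xh^{00}/\omega_0,\qquad(h^{00}-J)/\omega_0^2
\]
lie in $\cS^1$, and $P-P_0\in\mc W^1$. In each coefficient the Taylor terms of order less than $\tau$ in $1/r$ are independent of $z$. Being components of $\Gamma_\infty$-invariant tensors, the coefficients are almost periodic in $z$. We define $W_\circ$ by replacing each of them by its mean value in $z$. Then $W=P-P_0-W_\circ$ has the stated properties.
\end{proof}

Fix a smooth function $\eta(r)$ equal to $0$ for $r\leq2$ and to $1$ for $r\geq3$.

\begin{prop}\label{outgoing}
Let $a\in\rr$, with $a<2\tau$ if the cusp is Liouville. Let $p(s)=\pi_j(s)\psi$ with $\psi$ smooth. There is a family $\Phi(s)$ supported in the end such that, for all $\eps>0$,
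\[
\Phi-\eta\,r^{\sigma-j}p\in\cH^1_{\sigma-j-1+\eps},\qquad P\Phi\in\cH^{-1}_{\sigma-a}.
\]
Both families are meromorphic in $\Omega$, with poles only where $\sigma\in\nn_0$.
\end{prop}
\begin{proof}
Let $\mc A^i$ be the space of finite sums of terms $r^\sigma(\log r)^lc$, where $c\in\cS^i$ is meromorphic in $s$ with poles only where $\sigma\in\nn_0$. For $f=f(\omega)$ smooth, even and invariant, the equation $P_0u=r^{\sigma-i}(\log r)^lf$ has the solution
\begin{equation}\label{res}
u=l!\operatorname{Res}_{\zeta=0}\big(\zeta^{-l-1}r^{\sigma-i+\zeta}I(\sigma-i+\zeta)^{-1}f\big).
\end{equation}
It lies in $\Pi\mc A^i$ by Lemma \ref{ind}.

Suppose first that the cusp is Diophantine. Then $\Delta_z^{-1}$ is continuous on $\Pi^\perp C^\infty(\Sigma)$, by \eqref{dioph}. Among even invariant functions, put
\[
\mc E^i=\Pi\mc A^i+\Pi^\perp\mc A^{i+1},\qquad\mc F^i=\Pi\mc A^i+\Pi^\perp\mc A^{i-1}.
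\]
We have $D\mc E^i\subset\mc A^i$, and a $z$-derivative has mean zero. Hence $\mc W^1\mc E^i\subset\mc F^{i+1}$. Moreover $P_0$ maps $\mc E^i$ onto $\mc F^i/\mc F^{i+1}$: on the leading terms of the first summand use \eqref{res}, and on those of the second use $r^{-2}\Delta_z^{-1}$. Start from $P(r^{\sigma-j}p)\in\mc F^{j+1}$ and add corrections in $\mc E^{j+1},\mc E^{j+2},\dots$. After finitely many steps the error lies in $\mc A^i$ with $i>a$. We multiply the result by $\eta$. The required bounds follow from (b) and (c).

Now let the cusp be arbitrary and $a<2\tau$. If $\tau=\infty$, replace it by a positive integer larger than $a/2$. Apply the preceding iteration to $P_0+W_\circ$. It stays in the range of $\Pi$ and uses only \eqref{res}. It produces $\Phi_\circ=\Pi\Phi_\circ$ with the required leading term and $(P_0+W_\circ)\Phi_\circ\in\cH^{-1}_{\sigma-a}$. Take $G$ from Proposition \ref{osc} with $B$ large, and put
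\[
f_0=W\Phi_\circ,\qquad f_{i+1}=-W_\circ\eta Gf_i,\qquad\Psi=\sum_{i=0}^{\tau-1}\eta Gf_i .
\]
By Lemma \ref{struct} and \eqref{Wmap}, we have $f_i\in\Pi^\perp\cH^{-1}_{\sigma-j-\tau-i+\eps}$ and $\Psi\in\cH^1_{\sigma-j-\tau+\eps}$. For large $r$, $(P_0+W_\circ)\Psi=f_0-f_\tau$. So $\Phi=\Phi_\circ-\Psi$ satisfies
\[
P\Phi\equiv f_\tau-W\Psi\mod\cH^{-1}_{\sigma-a}.
\]
The right side lies in $\cH^{-1}_{\sigma-j-2\tau+\eps}$, which suffices since $a<2\tau$.
\end{proof}

\section{Continuation of the resolvent}

We write as if $M$ had one end. In general, the numbers $k,\sigma,\tau,a,\beta$ are attached to each end separately, and the conditions below are imposed in each end. The symbol $\cH^i_\beta$ now denotes the even functions $u\in H^{\mu+i}_{\rm loc}(M)$ such that $\eta u$ lies in the space of \S4, and similarly for $H_b^\mu$. Comparison of the volume forms gives
\begin{equation}\label{vol}
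L^2(X,dv_g)=\omega_0^{(n+1)/2}r^{k/2}L^2(X,dv_b).
\end{equation}

\subsection{A Fredholm problem}
Choose $\mu\geq1$ and $a\notin\mathbb Z$, with $a<2\tau$ if the cusp is Liouville. Next choose a real $s_0$ with $\nu(s_0)\in\nn$, large in terms of $n,\mu,a$. Finally let $\Omega$ be a bounded convex open set containing $s_0$, such that \eqref{mu} holds on $\overline\Omega$ and
\[
\re\sigma<a\quad\text{on }\Omega .
\]
Every compact subset of $\{\re s>s_X\}$ lies in such an $\Omega$.

For each $j\in\nn_0$ with $j<a$, choose smooth functions $\psi$ whose images under $\pi_j(s_0)$ form a basis of its range. Let $\Phi_1,\dots,\Phi_\ell$ be all the corresponding families from Proposition \ref{outgoing}. We make them holomorphic in $\Omega$ by multiplying them by a polynomial which equals $1$ at $s_0$. Define
\[
\mc P(s):\cH^1_{\sigma-a}\oplus\cc^\ell\to\cH^{-1}_{\sigma-a},\qquad(v,c)\mapsto P(s)\Big(v+\sum_ic_i\Phi_i(s)\Big).
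\]

\begin{prop}\label{fred}
The family $\mc P(s)$ is holomorphic and Fredholm on $\Omega$, and it is invertible at $s_0$.
\end{prop}
\begin{proof}
The weight $\beta=\re\sigma-a$ is negative and is not in $\re\sigma-\nn_0$. By Propositions \ref{osc} and \ref{mellin}, $\|u\|_{\cH^1_\beta}\leq C\|P_0u\|_{\cH_\beta^{-1}}$ for $u$ supported in $\{r>r_1\}$, if $r_1\geq r_0$. By \eqref{Wmap}, $P-P_0$ has norm $\mc O(1/r_1)$ on such functions. So the same estimate holds for $P$ if $r_1$ is large. With Corollary \ref{local} we obtain
\[
\|u\|_{\cH^1_\beta}\leq C\|Pu\|_{\cH_\beta^{-1}}+C\|u\|_{H^\mu(\{r<4r_1\})},\qquad u\in\cH^1_\beta .
\]
Thus $\mc P(s)$ has closed range and finite dimensional kernel. Its index is constant on $\Omega$, so it remains to prove invertibility at $s_0$. We set $s=s_0$; then $\sigma$ is a large negative integer.

\emph{Injectivity.} If $\mc P(v,c)=0$, then $u=v+\sum c_i\Phi_i$ lies in $\cH^1_{\sigma/2}$, and $x^su\in L^2(X)$ by \eqref{vol}. Since $g$ is complete and $s(n-s)<0$, this forces $u=0$. The leading terms of the $\Phi_i$ show that they are independent modulo $\cH^1_{\sigma-a}$. Hence $c=0$ and $v=0$.

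\emph{Surjectivity.} As the range is closed, it suffices to reach every even $f\in C_0^\infty(M)$. Put
\[
U=R_g(s)(J^{-1}r^{-2}x^{s+2}f),\qquad u=x^{-s}U .
\]
Let $\alpha=\mu+5$. For $r_2$ large, $\log\max(r,r_2)$ has $g$-gradient at most $2$. Since $s(s-n)>4\alpha^2$, the weighted energy estimate gives $r^\alpha U\in L^2(X)$.

We now use that $\nu$ is an integer. The operator $\Delta_{\bar g}-\nu x^{-1}\nabla x$ is the Laplacian of $\bar g+x^2g_{S^\nu}$ on $X\times S^\nu$, acting on functions of $X$. Regard $x$ and the point of $S^\nu$ as polar coordinates on $\rr^{\nu+1}$. By parity and the condition $|dx|_{\bar g}=1$, this metric extends smoothly across $\{x=0\}$. In the end it is uniformly equivalent to the flat metric. Its coefficients and the zeroth order terms of $J^{-1}r^{-2}P$ are bounded there with all their derivatives.

On the extended manifold, the condition $r^\alpha U\in L^2(X)$ reads $r^\alpha u/x\in L^2$. The set $\{x=0\}$ has codimension $\nu+1>4$, so it is removable for $L^2$ solutions. By interior elliptic estimates, $u$ is a smooth even function on $M$, and all its derivatives in $(w,z)$ are $\mc O(r^{1-\alpha})$. In particular $u\in\cH^1_{-1/2}$.

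We lower the weight from $-\frac12$ to $\sigma-a$ through non-integer values, in steps of length at most $\frac12$. Suppose that $u\in\cH^1_\beta$ and $Pu\in\cH^{-1}_{\sigma-a}$, and let $\beta'$ be the next weight. Let $\tilde u$ be $u$ cut off to large $r$. Then $P_0\tilde u\in\cH^{-1}_{\beta'}$ by \eqref{Wmap}. Proposition \ref{osc}(2) gives $\Pi^\perp\tilde u\in\cH^1_{\beta'}$. By Proposition \ref{mellin}, $\Pi\tilde u$ lies in $\cH^1_{\beta'}$ up to at most one term $\eta r^{\sigma-j}p_j$, where $\beta'<\sigma-j<\beta$, and so $j<a$. Subtracting the combination of the $\Phi_i$ with this leading term puts $u$ in $\cH^1_{\beta'}$ and keeps $Pu$ in $\cH^{-1}_{\sigma-a}$. After finitely many steps the original $u$ is written as $v+\sum c_i\Phi_i$ with $v\in\cH^1_{\sigma-a}$.
\end{proof}

By the analytic Fredholm theorem, $\mc P(s)^{-1}$ is meromorphic in $\Omega$ with poles of finite rank. If $\mc P(s)^{-1}f=(v,c)$, put $\mc R(s)f=v+\sum c_i\Phi_i$. Then
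\begin{equation}\label{Rmap}
\mc R(s):\cH^{-1}_{\sigma-a}\to\cH^1_{\sigma+\max(\eps,-a)},\qquad\eps>0 .
\end{equation}
For $s$ near $s_0$ we have $x^s\mc R(s)f\in L^2(X)$. Hence, for such $s$,
\begin{equation}\label{RR}
R_g(s)\varphi=x^s\,\mc R(s)\,Jr^2x^{-s-2}\varphi
\end{equation}
for every $\varphi\in L^2(X)$ such that $Jr^2x^{-s-2}\varphi$, extended evenly, is in $\cH^{-1}_{\sigma-a}$. With interior regularity, this continues $R_g(s):C_0^\infty(X)\to C^\infty(X)$ to $\{\re s>s_X\}$, with poles of finite rank.

\subsection{Weighted $L^2$ spaces}
Let $\mc V$ consist of the vector fields $x\pl_w$ and $\omega_0\pl_z$ in the end, and of $x$ times the coordinate vector fields in finitely many charts covering the rest of $M$. Let $H^q_{\mc V}$ be the space of functions on $X$ whose $\mc V$-derivatives of order at most $q$ lie in $L^2(X,dv_g)$. Even extension gives an inclusion
\begin{equation}\label{embed}
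\omega_0^{\gamma-(n+1)/2}r^{-k/2}H^q_{\mc V}\subset H_b^\gamma,\qquad0\leq\gamma\leq q .
\end{equation}
For $\gamma=0$ and $\gamma=q$ this follows from \eqref{vol} and the density of $C_0^\infty(X)$. The other cases follow by complex interpolation.

\begin{lem}\label{smooth}
Let $0\leq N\leq N'$, and let $s_1$ be real and large in terms of $N'$. Then $R_g(s_1)^q:\rho^NL^2\to\rho^NH^q_{\mc V}$ is bounded for every $q\in\nn$.
\end{lem}
\begin{proof}
Since $|d\log\rho|_g$ is bounded, $R_g(s_1)$ preserves $\rho^NL^2$. It is enough to show that $U,\Delta_gU\in\rho^NH^q_{\mc V}$ imply $U\in\rho^NH_{\mc V}^{q+1}$. We argue in the end; the other charts are treated in the same way.

Let $X_i$ run over $x\pl_w,x\pl_z$. Then $J\Delta_g$ is a sum of terms $X^\alpha cX^{\alpha'}$ with $|\alpha|,|\alpha'|\leq1$ and $c\in\cS^0$. This form is stable under commutation with $V\in\mc V$. Indeed, $V$ preserves $\cS^0$, and $[V,X_i]$ is a combination of the $X_j$ with $z$-independent coefficients in $\cS^0$. By induction on $|\gamma|\leq q$ we therefore have
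\[
J\Delta_gV^\gamma U=f+\sum X_if_i,\qquad f,f_i\in\rho^NL^2 ,
\]
and the weighted Caccioppoli inequality gives $X_iV^\gamma U\in\rho^NL^2$, which continues the induction. The integration by parts is justified by cutoffs depending on $\rho/\eps$, whose gradients are bounded. Each $V$ is a bounded multiple of some $X_i$, so the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th1}]
By Lemma \ref{geom} we may use $\rho^N$ as the weight. Write $\la=\re s-n/2$. First consider a point $s$ with
\begin{equation}\label{region}
\re s>s_X,\qquad N>\max(-\la,\la+\tfrac32).
\end{equation}
Since $\re\sigma/2\leq-\la<N$, we can choose $\mu$ and $a\notin\mathbb Z$ such that
\[
\max(1,-2\la-\tfrac12)<\mu<N-\la-\tfrac12,\qquad\re\sigma<a,\qquad|a-\re\sigma/2|<N,
\]
and $a<2\tau$ if the cusp is Liouville. Choose $s_0$ and $\Omega\ni s$ accordingly, and let $q\geq\mu$. With $\delta=s(n-s)-s_1(n-s_1)$, the resolvent identity and \eqref{RR} give
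\begin{equation}\label{ident}
R_g(s)=\sum_{i<q}\delta^iR_g(s_1)^{i+1}+\delta^q\,x^s\,\mc R(s)\,Jr^2x^{-s-2}R_g(s_1)^q .
\end{equation}
If $s_1$ is large enough, Lemma \ref{smooth} and \eqref{embed} show that both sides are meromorphic in all of $\Omega$ as operators on $C_0^\infty(X)$. They agree near $s_0$, hence everywhere.

We estimate the last term near the given point. By \eqref{embed} and the inequality $N-\la-\frac32>\mu-1$,
\[
Jr^2x^{-s-2}\rho^NH^q_{\mc V}\subset r^{\sigma/2-N}H_b^{\mu-1}\subset\cH^{-1}_{\sigma-a}.
\]
By \eqref{vol}, $x^su\in\rho^{-N}L^2(X)$ means that
\[
\omega_0^{N+\la-1/2}r^{-N-\sigma/2}u\in L^2(dv_b).
\]
Since $N+\la>0$, the trace theorem shows that this holds for $u\in r^{N+\sigma/2}H^1_b$. This space contains the range of \eqref{Rmap} if $\eps$ is small. All the inequalities are strict, so $\rho^NR_g(s)\rho^N$ is meromorphic on $L^2(X)$ in the region \eqref{region}. By Lemma \ref{geom} the same is true in the region $\la>0$, $N>0$.

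Let $\mc O$ be the union of these two regions in the $(\la,N)$-plane. It is open and connected. Since $s_X-n/2\leq-1$, its closure contains $(-\frac34,\frac34)$ and $(0,0)$. Its convex hull is therefore
\[
\{\la>s_X-n/2,\ N>\max(0,-\la)\}.
\]
Take a nonzero holomorphic function $\varpi$ on $\{\re s>s_X\}$ which cancels the poles of $R_g(s)$. Then $\varpi(s)\rho^NR_g(s)\rho^N$ is holomorphic in the two complex variables $(s-n/2,N)$ on the tube over $\mc O$. By Bochner's theorem \cite[Theorem 2.5.10]{Ho}, every holomorphic function on a connected tube extends to its convex hull. The extension map is continuous by the open mapping theorem. Applied to matrix elements, it therefore extends our family as a holomorphic family of bounded operators. We divide by $\varpi$. The polar parts have finite rank because they do on $C_0^\infty(X)$.
\end{proof}

\begin{remark}\label{sharpN}
Suppose that $\{x=0\}\neq\emptyset$ and $s\notin n/2-\nn$. Solving in powers of $x^2$ gives an even $u\in C_0^\infty(M)$, not identically zero on $\{x=0\}$, with $Pu=\mc O(x^\infty)$. Where $\mc P(s)$ is invertible we have $\mc R(s)Pu=u$. So $R_g(s)$ maps a function lying in every $\rho^{N'}L^2$ to $x^su$, which is not in $\rho^{-N}L^2$ if $\re s\leq n/2-N$.
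\end{remark}

\section{The resolvent when a cusp is Liouville}

We prove Theorem \ref{th2}. From now on $g_0$ is hyperbolic, $\tau\in\nn$ is fixed, and the coordinates refer to the given Liouville cusp. Necessarily $d\geq2$, so $n\geq3$.

\subsection{The perturbation}
Since \eqref{dioph} fails, there are distinct $b_i\in(0,\frac13)$ such that $m_i=m(b_i)$ is finite and
\[
m_i\geq2^i,\qquad b_i\leq m_i^{-i}.
\]
A function of least degree in the definition of $m(b_i)$ can be taken real and homogeneous in $y$. By minimality it is harmonic in $y$. Let $Y_i(y/|y|,z)$ be its restriction to $\Gamma_\infty\backslash(S^{d-1}\times\rr^k)$, normalized in $L^2$. It is an eigenfunction of the Laplacian there, so each of its $C^l$ norms is bounded by a power of $m_i$.

Fix a real even function $\vartheta\not\equiv0$ in $C_0^\infty(\{\frac14<|\omega_0|<\frac12\})$. Let $\mathfrak s$ be the Fr\'echet space of real sequences $\varepsilon$ with $\varepsilon_i=\mc O(m_i^{-l})$ for all $l$. For $\varepsilon\in\mathfrak s$ put
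\[
\phi=\sum_i\varepsilon_i\phi_i,\qquad\phi_i=\eta(r)r^{-\tau}\vartheta(\omega_0)Y_i .
\]
Then $\phi\in\cS^\tau$, $\Pi\phi=0$, and $\phi$ vanishes near $x=0$. Hence $g_t=e^{2t\phi}g_0$ satisfies Definition \ref{def}. With $J=e^{(n+1)t\phi}$, its operator \eqref{defP} is
\begin{align*}
P^{(t)}&=r^2x^{-s-2}\big(\nabla^*e^{(n-1)t\phi}\nabla-s(n-s)e^{(n+1)t\phi}\big)x^s\\
&=P^{(0)}+tW_1+t^2W_2+\cdots,
\end{align*}
where $\nabla$ and $\nabla^*$ refer to $g_0$, and $W_l\in\mc W^{l\tau}$ is supported in $\operatorname{supp}\phi$. Fix a nonzero $\varphi\geq0$ in $C_0^\infty(X)$, supported off the end, and put
\[
\Xi(t,s)=\int_X\varphi\,R_{g_t}(s)\varphi\,dv_{g_0},\qquad\Xi_2(s)=\tfrac12\pl_t^2\Xi(0,s).
\]

The function $\Xi$ extends meromorphically to $\cc\times\{\re\sigma<2\tau\}$. Indeed, $P^{(t)}$ is elliptic for complex $t$ and independent of $t$ near $x=0$. Lemma \ref{struct} and the second construction of Proposition \ref{outgoing} apply to it, with entire dependence on $t$. So does the a priori estimate of Proposition \ref{fred}. For $a<2\tau$ we obtain a holomorphic Fredholm family on $\cc\times\Omega$, invertible at $(t,s_0)$ for every real $t$, and its inverse is meromorphic. This also shows that, for each real $t$, $\Xi$ is holomorphic near $(t,s)$ for all $s$ outside a discrete set.

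\subsection{The second variation}
We apply \S6 to $g_0$, with $a>2\tau+4$. We take $\Omega\subset\{\re\sigma<2\tau+4\}$ containing the real point $s_*$ at which $\sigma=2\tau+2$. Countably many such sets cover the line $\re\sigma=2\tau$, which is the line of Theorem \ref{th2}. Let $G$ be given by Proposition \ref{osc} with $B$ large.

The operators $P_0$ and $W_l$ are symmetric for the bilinear pairing
\[
(u,f)=\int_{x>0}uf\,\omega_0^\nu r^{-\sigma}dv_b=\int_X(x^su)(r^{-2}x^{s+2}f)\,dv_{g_0}.
\]
We use it only for $f$ supported in $\{r\geq2,\ |\omega_0|\geq\frac14\}$. For such $f$,
\begin{equation}\label{pair}
|(u,f)|\leq C\|u\|_{\cH^1_\beta}\|f\|_{\cH^{-1}_{\beta'}}\qquad\text{if }\re(\beta+\beta')\leq\re\sigma .
\end{equation}
The function $x^sr^\sigma=\omega_0^sr^{k-s}$ is annihilated by $\Delta_{g_0}-s(n-s)$. It follows that $W_1r^\sigma=\sum\varepsilon_if_i$, where
\[
f_i=-r^\sigma\Big((n-1)\Big((k-s)r\pl_r+s\frac{1-\omega_0^2}{\omega_0}\pl_{\omega_0}\Big)+\frac{2s(n-s)}{\omega_0^2}\Big)\phi_i .
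\]
For $r\geq3$ we have $f_i=r^{\sigma-\tau}F_s(\omega_0)Y_i$, with
\[
F_s=-(n-1)s\frac{1-\omega_0^2}{\omega_0}\vartheta'+\Big((n-1)\tau(k-s)-\frac{2s(n-s)}{\omega_0^2}\Big)\vartheta .
\]
The function $F_s$ never vanishes identically. This is clear for $s=0$, and for $s\neq0$ it follows from uniqueness for first order equations, since $\vartheta$ has compact support. Put
\[
T_i(s)=(Gf_i,f_i).
\]
By \eqref{pair}, $T_i$ is holomorphic in $\Omega\cap\{\re\sigma<2\tau\}$, and is locally bounded there by a power of $m_i$.

\begin{lem}\label{second}
There is a meromorphic function $c\not\equiv0$ on $\Omega$ such that $\Xi_2-c^2\sum_i\varepsilon_i^2T_i$ continues meromorphically to $\Omega\cap\{\re\sigma<2\tau+1\}$.
\end{lem}
\begin{proof}
Let $u=x^{-s}R_{g_0}(s)\varphi$. For $s$ near $s_0$, the Neumann series in the energy space gives
\[
\Xi_2=(u_1,W_1u)-(u,W_2u),
\]
where $u_1$ is the solution of $P^{(0)}u_1=W_1u$ with $x^su_1\in L^2(X)$.

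For $g_0$ the outgoing solutions need no corrections. So in the end $u=u^\circ+u'$, where $u'\in\cH^1_{\sigma-a}$ and
\[
u^\circ=c(s)r^\sigma+\sum_{1\leq j<a}r^{\sigma-j}p_j(s,\omega).
\]
All these terms are meromorphic in $\Omega$. The leading coefficient is independent of $\omega$ by Lemma \ref{ind}. At $s_0$ the function $u$ is positive. In the end, the integral $\int_\Sigma u|\omega_0|^\nu$ is annihilated by $r\pl_r(r\pl_r-\sigma)$, so it is a nonzero combination of $1$ and $r^\sigma$. Hence $u\notin\cH^1_{\sigma-1/2}$, and $c(s_0)\neq0$.

Since $\Pi\phi=0$, we have $W_1u^\circ\in\Pi^\perp\cH^{-1}_{\sigma-\tau+\eps}$. Let $\tilde\eta(r)$ be supported in $\{r>1\}$ and equal to $1$ near $\{r\geq2\}$. By uniqueness in $L^2$, near $s_0$,
\[
u_1=\tilde\eta GW_1u^\circ+v,\qquad v=\mc R(s)\big(W_1u-P_0\tilde\eta GW_1u^\circ\big).
\]
The argument of $\mc R(s)$ equals $W_1u'$ for large $r$, so it is meromorphic in $\Omega$ with values in $\cH^{-1}_{\sigma-a}$. Thus $v$ has a decomposition $v^\circ+v'$ like that of $u$.

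We insert these decompositions in $\Xi_2$. The term $(v^\circ,W_1u^\circ)$ vanishes, because $v^\circ$ is independent of $z$. Every term containing $u'$ or $v'$ is meromorphic in $\Omega$, by \eqref{pair} and $a>\re\sigma$. There remains
\[
(GW_1u^\circ,W_1u^\circ)-(u^\circ,W_2u^\circ).
\]
By \eqref{pair}, replacing $u^\circ$ by $cr^\sigma$ changes this by a function meromorphic in $\re\sigma<2\tau+1$. The integral $(r^\sigma,W_2r^\sigma)$ is an entire multiple of $\int_3^\infty r^{\sigma-2\tau-1}dr$ plus an entire function, so it is meromorphic. Finally $(Gf_i,f_{i'})=0$ for $i\neq i'$, since $G$ commutes with the $\Pi_b$.
\end{proof}

\begin{lem}\label{large}
For large $i$, $T_i$ continues holomorphically to $\Omega\cap\{\re\sigma<2\tau+2\}$. If $\dd$ is a disc in this set centred on the line $\re\sigma=2\tau$, then $m_i^{-l}\sup_\dd|T_i|\to\infty$ for every $l$.
\end{lem}
\begin{proof}
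We omit the index $i$, and take it so large that Proposition \ref{osc}(3) applies. Put
\[
f''=\eta(br)f,\quad f'=f-f'',\quad\Psi=(br)^{-2}f'',\quad\tilde f=f-P_0\Psi=f'-r^2L\Psi .
\]
For $\re\sigma<2\tau$ we have $Gf=\Psi+G\tilde f$, and $(G\tilde f,P_0\Psi)=(\Psi,\tilde f)$ by symmetry. Hence
\begin{equation}\label{split}
T_i=(\Psi,f'')+(\Psi,f'+\tilde f)+(G\tilde f,\tilde f).
\end{equation}
The functions $f'$ and $\tilde f$ are supported in $\{r\geq2\}$. Together with any fixed number of derivatives on the cylinder, they are
\[
\mc O\big(m^Cr^{\re\sigma-\tau}\min(1,(br)^{-2})\big).
\]
The same bound holds for $\Psi$. These three functions are therefore holomorphic in $\Omega$ with values in $r^{\sigma/2}H^\mu_b$. Their norms are $\mc O(m^Cb^{\tau-\re\sigma/2})$, locally uniformly on $\Omega'=\Omega\cap\{\re\sigma>2\tau\}$. We use Cauchy--Schwarz for the second term of \eqref{split}, and \eqref{pair} with $\beta=\beta'=\sigma/2$ for the third. Both are holomorphic in $\Omega$ and locally $\mc O(m^Cb^{2\tau-\re\sigma})$ on $\Omega'$. The first term is
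\[
(\Psi,f'')=b^{2\tau-\sigma}\int_0^\infty\eta(r)^2r^{\sigma-2\tau-3}dr\int_0^1F_s^2\,\omega_0^\nu(1-\omega_0^2)^{d/2-1}d\omega_0 .
\]
The integral in $r$ is $(2\tau+2-\sigma)^{-1}$ plus an entire function. This proves the continuation.

It follows that $\tilde T=(2\tau+2-\sigma)b^{\sigma-2\tau}T_i$ is holomorphic on the convex set $\Omega'$ and is locally $\mc O(m^C)$ there. Since $F_{s_*}$ is real and nonzero, $\tilde T(s_*)$ is a positive number independent of $i$. Let $\dd'$ be a disc with closure in $\dd\cap\Omega'$. The three circles theorem, applied along a chain of discs from $\dd'$ to $s_*$, gives $\theta\in(0,1)$ such that
\[
\tilde T(s_*)\leq(\sup_{\dd'}|\tilde T|)^\theta(Cm^C)^{1-\theta}.
\]
Thus $\sup_{\dd'}|T_i|\geq m_i^{-C'}b_i^{-\delta}$ for some $C',\delta>0$. The lemma follows from $b_i\leq m_i^{-i}$.
\end{proof}

\begin{prop}\label{natural}
For $\varepsilon$ outside a meagre subset of $\mathfrak s$, the function $\Xi_2$ has no meromorphic continuation across any point of the line $\re\sigma=2\tau$.
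\end{prop}
\begin{proof}
Fix $\Omega$, a disc $\dd$ as in Lemma \ref{large}, and $C_0\in\nn$. Consider the set of $\varepsilon$ for which $\sum\varepsilon_i^2T_i$ continues holomorphically to $\dd$ with modulus at most $C_0$. It is closed, by Montel's theorem. Suppose that it has an interior point. Then it has a finitely supported one, say $\varepsilon^0$. For some $l$ and all large $i$, it also contains the sequence obtained from $\varepsilon^0$ by putting $m_i^{-l}$ in the $i$-th place. Subtraction gives $\sup_\dd|T_i|\leq2C_0m_i^{2l}$, contrary to Lemma \ref{large}. So the set is nowhere dense.

If $\Xi_2$ continues across a point of the line, then so does $\sum\varepsilon_i^2T_i$, by Lemma \ref{second}. This sum is then holomorphic and bounded on a disc $\dd$ with rational centre and radius. Hence $\varepsilon$ lies in one of countably many sets of the above kind.
\end{proof}

\subsection{From the second variation to the resolvent}
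We use the theorem, going back to Levi, that a meromorphic function on a domain in $\cc^2$ extends meromorphically to the envelope of holomorphy of that domain \cite[\S3.6]{JP}. The envelope of a complete Reinhardt domain is its logarithmically convex hull.

\begin{proof}[Proof of Theorem \ref{th2}]
Fix $\varepsilon$ as in Proposition \ref{natural}. Let $\dd$ be a disc centred on the line $\re\sigma=2\tau$, and let $C_0\in\nn$. Let $E$ be the set of real $t$ for which $\Xi(t,\cdot)$ continues holomorphically to $\dd$ with modulus at most $C_0$. It is closed, by Montel's theorem and the joint holomorphy noted in \S7.1. As before, it suffices to show that $E$ has empty interior.

Suppose that $E$ contains an interval centred at $t_0$. Choose a point $s_2$ with $\re\sigma<2\tau$, close to the centre of $\dd$, such that $\Xi$ is holomorphic near $(t_0,s_2)$. Choose $\varrho<\varrho'$ so that the disc $\{|s-s_2|<\varrho\}$ crosses the line and $\{|s-s_2|<\varrho'\}\subset\dd$. Write $\Xi=\sum_j\xi_j(t)(s-s_2)^j$. Cauchy's inequalities give $|\xi_j|\leq C_0\varrho'^{-j}$ on the interval, and $|\xi_j|\leq C\delta^{-j}$ on a complex disc about $t_0$, for some small $\delta>0$. By the two-constants theorem, $|\xi_j|\leq C\varrho^{-j}$ on a smaller disc $\{|t-t_0|<\delta'\}$. Therefore $\Xi$ is meromorphic on
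\[
\big(\cc\times\{|s-s_2|<\delta\}\big)\cup\big(\{|t-t_0|<\delta'\}\times\{|s-s_2|<\varrho\}\big).
\]
This is a complete Reinhardt domain centred at $(t_0,s_2)$, with envelope $\cc\times\{|s-s_2|<\varrho\}$. So $\Xi$ and $\pl_t^2\Xi$ are meromorphic on this product. They are holomorphic near some points of $\{t=0\}$, so their restrictions to $\{t=0\}$ are meromorphic. Thus $\Xi_2$ continues to $\{|s-s_2|<\varrho\}$, which contradicts Proposition \ref{natural}.
\end{proof}

\end{document}
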